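\documentclass[10pt]{amsart}

\usepackage{amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\def\qq{\mathbb{Q}}
\def\rr{\mathbb{R}}
\def\zz{\mathbb{Z}}
\def\CC{\mathbb{C}}
\def\mm{\mathcal{M}}
\def\oo{\mathcal{O}}
\def\xx{\mathcal{X}}
\def\yy{\mathcal{Y}}
\def\dd{\mathcal{D}}
\def\GS{\langle \Delta_\xi,\Delta_\xi\rangle}
\def\oma{(\omega,\omega)_a}
\def\vol{\widehat{\mathrm{vol}}}
\def\hx{\hat{\xi}}
\def\hD{\hat{\Delta}}

\numberwithin{equation}{section}

\begin{document}

\title[Positivity of the Gross-Schoen height]{Positivity of the Gross-Schoen height for general curves of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove that the canonical Gross-Schoen cycle of a curve over a number field has positive height whenever the Seshadri constant of the diagonal in the square of the curve exceeds an absolute constant. This establishes a conjecture of S. Zhang, an instance of the arithmetic Hodge index conjecture in codimension two, at every algebraic point of an explicit Zariski dense open subset of $\mathcal{M}_g$ for all large $g$. The theorem applies to every smooth complete intersection curve of large genus. As a consequence, the Ceresa cycle of each of these curves has infinite order.
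\end{abstract}

\maketitle

\thispagestyle{empty}

\section{Introduction}

Let $X$ be a smooth, projective and geometrically connected curve of genus $g\geq 2$ over a number field $k$, with semistable reduction. Let $\xi=\omega_X/(2g-2)$ in $\mathrm{Pic}(X)_\qq$, and let $\Delta_\xi\in \mathrm{CH}^2(X^3)_\qq$ be the modified diagonal cycle of B. Gross and C. Schoen \cite{gs} with base point $\xi$. This cycle is homologically trivial and has a well-defined Beilinson-Bloch height. S. Zhang proved in \cite{zh}, Theorem 1.3.1 that
\begin{equation} \label{zhang}
\GS=\frac{2g+1}{2g-2}\,\oma-\varphi(X)\,,\qquad \varphi(X)=\sum_v \varphi(X_v)\log Nv \,.
\end{equation}
Here $\oma\geq 0$ is the admissible self-intersection of the dualizing sheaf, $v$ runs through the places of $k$, and $\varphi(X_v)\geq 0$ is the local $\varphi$-invariant. Any other base point gives a height that is at least as large.

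The arithmetic Hodge index conjecture of Gillet-Soul\'e predicts that $\GS\geq 0$, with equality only if $\Delta_\xi=0$. This is Conjecture 1.4.1 of \cite{zh}, and it is a principal motivation for the study of $\varphi$ and of the related $\lambda$-invariant in R. de Jong's paper \cite{dj}. We prove the conjecture under a purely geometric condition on $X$.

\begin{definition} Let $X$ be a smooth projective curve of genus $g\geq 2$ over a field of characteristic zero, and let $\Delta\subset X\times X$ be the diagonal. The \emph{Seshadri constant of the diagonal} is
\[ \sigma(X)=\max\,\{\sigma\geq 0 : K_{X\times X}-\sigma\Delta \textrm{ is nef}\,\}\,. \]
\end{definition}

Our main result is the following.

\begin{thm} \label{main} There are absolute constants $\sigma_0,c>0$ such that for every number field $k$ and every curve $X$ over $k$ as above with $\sigma(X)\geq\sigma_0$, we have
\[ \GS\geq c\,\oma \qquad\textrm{and}\qquad \GS\geq c\,g\,[k:\qq]\,. \]
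\end{thm}

Taking the self-intersection of a nef class shows that $\sigma(X)^2\leq 4g-4$, so the hypothesis forces the genus to be large. Among curves of large genus it is a mild condition, and it can often be checked.

\begin{thm} \label{examples} There is an absolute constant $n_0$ such that $\sigma(X)>\sigma_0$ in each of the following cases, where all properties refer to an algebraic closure of the ground field:
\begin{itemize}
\item[(a)] $X$ is a smooth complete intersection in a projective space, for instance a smooth plane curve, and $g\geq n_0$;
\item[(b)] the jacobian of $X$ has endomorphism ring $\zz$, and the gonality of $X$ is at least $n_0$;
\item[(c)] for some embedding of the ground field into $\CC$, every closed hyperbolic geodesic on $X(\CC)$ has length at least $n_0$;
\item[(d)] $g\geq n_0$, and every irreducible correspondence $D\neq\Delta$ on $X$ with both degrees at most $n_0$ has at most $g/n_0$ fixed points, counted with multiplicity.
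\end{itemize}
\end{thm}

\begin{cor} \label{open} For all sufficiently large $g$, the condition $\sigma(X)>\sigma_0$ defines a Zariski dense open subset $U_g$ of $\mm_g$ over $\qq$. There is $c_g>0$ such that every curve $X$ over a number field $k$ with moduli point in $U_g$ satisfies
\[ \GS\geq c_g\,[k:\qq]\,\max\{h_\mathrm{F}(X),1\}\,, \]
where $h_\mathrm{F}$ is the stable Faltings height.
\end{cor}

\begin{cor} \label{ceresa} Let $X$ be a curve with $\sigma(X)>\sigma_0$ over any field of characteristic zero. Then $\Delta_\xi$ and the Ceresa cycle $X-[-1]_*X$ based at $\xi$ are non-zero in the Chow groups with rational coefficients. In particular this holds for every smooth plane curve of sufficiently large degree.
\end{cor}

Some hypothesis on $X$ is needed for strict positivity, since $\Delta_\xi$ vanishes for hyperelliptic curves. We do not prove Zhang's conjecture for all curves: our method says nothing in small genus or, for example, for trigonal curves. We have not computed the constants.

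Write $\xi_i=p_i^*\xi$ on $X\times X$. Theorem \ref{main} will be deduced from

\begin{thm} \label{key} There are absolute constants $g_0$ and $0<\kappa<1$ with the following property. Suppose that $g\geq g_0$, and that $a,b\in[3,g]$ are rational numbers such that $L=a\xi_1+b\xi_2-\Delta$ is ample. Then
\[ \GS\geq \kappa\,\varphi(X)-\frac{3(a+b-2)(ab-a-b)}{(2g-2)^2}\,\oma\,. \]
\end{thm}

If $\sigma(X)$ is large, we can choose $L$ so that the coefficient of $\oma$ is smaller than $\kappa/2$. Comparison with (\ref{zhang}) then gives Theorem \ref{main}.

The proof of Theorem \ref{key} has a global and a local part. With admissible metrics, the arithmetic self-intersection of $L$ is $-\GS$ plus a multiple of $\oma$. In Section \ref{global} we give an upper bound for this self-intersection that is valid for a large class of metrics on $L$: positivity is only needed along the fibers of one projection. This leaves room to vary the metric, and we do so in the direction of the Green's function, truncated near the diagonal. At each place $v$ the first variation is comparable to $\varphi(X_v)$. The higher variations are $O(\varphi(X_v))$ with an \emph{absolute} implied constant, so a fixed small variation gains a fixed fraction of $\varphi(X)$. At finite places this uniformity follows from a theorem of Z. Cinkir (Section \ref{finite}). At archimedean places we prove an analogue of his theorem (Section \ref{infinite}).

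\section{Number theoretic context} \label{context}

We briefly compare our results with earlier work. Nothing in this section is used in the proofs.

Over function fields of characteristic zero, $\GS\geq 0$ follows from Hodge theory \cite{zh}. Over number fields, the conjecture amounts to the inequality $\oma\geq\frac{2g-2}{2g+1}\varphi(X)$. De Jong \cite{djnt} proved this with the constant $\frac{2}{3g-1}$. R. Wilms \cite{wi1} obtained the constant $\frac{g-1}{2g+1}$, half of the conjectured one, from the Hodge index theorem for divisors on self-products of $X$. For the curves in Theorem \ref{main} we obtain a constant that is strictly larger than the conjectured one.

The closest result to ours is due to Z. Gao and Zhang \cite{gz}. For every $g\geq 3$ they show that on some dense open subset of $\mm_g$ the normalized height of $\Delta_\xi$ is at least $\epsilon h_\mathrm{F}-C$, with $\epsilon>0$ and $C$ depending on $g$. This gives positivity for curves of large Faltings height, and leaves the sign undetermined on a set of bounded height. For large $g$, Corollary \ref{open} removes the constant $C$, on an explicit open set.

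Corollary \ref{ceresa} should be compared with the results on the torsion locus of the Ceresa cycle in \cite{gz}, \cite{ha} and \cite{kt}. Non-vanishing for individual curves over number fields has been proved by other methods, for instance for many Fermat curves in \cite{em}, and by means of semistable reduction in \cite{ss}. There are non-hyperelliptic curves of small genus with $\Delta_\xi=0$, among them smooth plane quartics \cite{ls} \cite{qz}.

By the Noether formula, (\ref{zhang}) can be rewritten as
\[ \deg\det \mathrm{R}\pi_*\omega=\frac{g-1}{6(2g+1)}\GS+\sum_v\lambda(X_v)\log Nv\,, \]
see \cite{dj}, Section 2. The main theorem of \cite{dj} identifies $(8g+4)\lambda$ at an archimedean place with the $\beta$-invariant of Hain and Reed, up to a constant. For curves with $\sigma(X)\geq\sigma_0$, Theorem \ref{main} thus proves the arithmetic slope inequality
\[ \deg\det \mathrm{R}\pi_*\omega>\sum_v\lambda(X_v)\log Nv \]
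(\cite{zh}, Conjecture 1.4.6). For fibered complex surfaces, the principle that slope inequalities improve when the general fiber is less special is well known, see for example \cite{lz}.

Several of our tools are borrowed. Unbalanced divisors $a\xi_1+b\xi_2-\Delta$ go back to P. Vojta \cite{vo}, and Seshadri constants of the diagonal were studied by J.-M. Hwang and W.-K. To \cite{ht}. Section \ref{global} integrates X. Yuan's arithmetic Siu inequality \cite{yu1} along a segment, in the spirit of H. Chen's work \cite{ch2} on the derivative of the volume. Hyperbolic geometry was used to bound $\varphi$ from below in \cite{yyz}.

\section{Preliminaries} \label{prelim}

We use adelic metrized line bundles in the sense of \cite{zhsmall} and \cite{yz}, with rational coefficients and in additive notation. A hat indicates a metric, and $(L\cdot M)$ denotes a geometric intersection number. All our statements are invariant under finite extensions of $k$. We may therefore assume that $k$ is totally imaginary and that the reduction of $X$ is split semistable.

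Let $f=(f_v)$ be a collection of continuous functions on the analytic spaces at the places of $k$, almost all zero. We write $\oo(f)$ for the trivial bundle with $-\log\|1\|_v$ equal to $f_v\log Nv$ for finite $v$, and equal to $f_v$ for archimedean $v$. Its curvature at $v$ is denoted by $dd^cf_v$; over $\CC$ we have $dd^c=\frac{i}{\pi}\partial\overline\partial$. On a surface, for integrable bundles,
\[ \oo(f)\cdot\hat L\cdot\hat M=\sum_v \log Nv\int f_v\,c_1(\hat L)\,c_1(\hat M)\,. \]
For $t\in\rr$ we write $[t]$ for the pullback of a metrized line bundle of degree $t$ on $\mathrm{Spec}\,\oo_k$, so that $[t]\cdot\hat L\cdot\hat M=t\,(L\cdot M)$. We write $\hat P\leq\hat L$ if $\hat L-\hat P$ is effective, that is, if a positive multiple has a non-zero section of norm at most one everywhere.

On a projective surface over $k$ we have the following facts; see \cite{yz}, Sections 4.1 and 5.2 for the adelic setting.
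\begin{itemize}
\item[(V1)] The product of an effective class and two nef classes is non-negative. If $L$ is ample then $\hat L+[t]$ is big for large $t$, and it is nef for large $t$ if moreover $\hat L$ is semipositive.
\item[(V2)] If $\hat P,\hat Q$ are nef then $\vol(\hat P)=\hat P^3$ and $\vol(\hat P-\hat Q)\geq\hat P^3-3\hat P^2\hat Q$ (Yuan \cite{yu1}).
\item[(V3)] If $\hat L$ is big and $\eta>0$, then on some birational model there is a nef $\hat P\leq\hat L$ with $\hat P^3\geq\vol(\hat L)-\eta$ (Chen \cite{ch1}, Yuan \cite{yu2}).
\end{itemize}

Next we recall the admissible metrics from \cite{zhadm} and \cite{zh}; see also \cite{wi1} and \cite{yu3}. Let $\hx$ be $\xi$ with its admissible metric. It is nef. Its curvature at a place $v$ is the admissible probability measure $\mu$, and we put $e=\hx^2=\oma/(2g-2)^2$.

On $X\times X$ we have the bundles $\hx_i=p_i^*\hx$, with curvature $\mu_i$, and the admissible bundle $\hD$, with curvature $\Gamma$. The restriction of $\hD$ to the diagonal is $-(2g-2)\hx$. The Green's function $h$ of $\hD$ is symmetric, tends to $+\infty$ along the diagonal, and satisfies $\int h(x,y)\mu(y)=0$. We have $\Gamma\mu_i=\mu_1\mu_2$. Putting $\beta=2\mu_1\mu_2-\Gamma^2$, we have
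\begin{equation} \label{phi} \varphi(X_v)=-\int h\,\Gamma^2=\int h\,\beta \end{equation}
by \cite{zh}, Sections 2.5 and 3.5. The intersection numbers are
\begin{equation} \label{table}
\begin{gathered}
\hx_i^3=0\,,\qquad \hx_1^2\hx_2=\hx_1\hx_2^2=\hD\hx_i\hx_j=e\,,\\
\hD^2\hx_i=-(2g-2)e\,,\qquad \hD^3=\oma-\varphi(X)\,.
\end{gathered}
\end{equation}

Finally, pull back the canonically metrized symmetric theta class along the map $(x,y)\mapsto m(x-\xi)+n(y-\xi)$. Up to a constant $[t]$ and a positive factor, the result is $gm^2\hx_1+gn^2\hx_2-mn(\hD-\hx_1-\hx_2)$; see \cite{wi1}, or \cite{yu3}, Section 2. Taking $m=2gn$ we see that
\begin{equation} \label{theta} (1+2g^2)\,\hx_1+\tfrac32\,\hx_2-\hD \quad\textrm{is semipositive.} \end{equation}

\section{A global inequality} \label{global}

For semipositive $\hat L$ the next result follows from Zhang's inequality on successive minima. The point is that $\hat L$ itself need not be semipositive.

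\begin{prop} \label{siu} Let $\hat L$ be an integrable adelic line bundle on $X\times X$ with $L$ ample. Suppose that $\hat L+p_1^*\hat M$ is semipositive for some semipositive $\hat M$ on $X$ of positive degree. Then
\[ \hat L^3\leq 3\,(L^2)\;\hat L\cdot\hx_1\cdot\hx_2\,. \]
\end{prop}

\begin{proof} Put $\hat A=p_1^*\hat M$. After adding a constant to $\hat M$ we may assume that $\hat M$ and $\hat H=\hat L+\hat A$ are nef. Choose $t\geq\hat M^2/\deg M$ so large that $\hat L+[t]$ is big, and put $\hat L_u=\hat L+[t]+u\hat A$ for rational $u\in[0,1]$. These bundles are big, and $\hat L_1$ is nef. Adding $[t]$ changes both sides of the desired inequality by $3t(L^2)$, so it suffices to treat $\hat L_0$.

Let $\hat P\leq\hat L_u$ be nef on a birational model. We claim that
\begin{equation} \label{mono} \hat P^2\hat A\leq\hat L_u^2\hat A\,. \end{equation}
The difference of the two sides is $\hat E\hat P\hat A+\hat E\hat L_u\hat A$, where $\hat E=\hat L_u-\hat P$ is effective. The first term is non-negative. Since $\hat L_u=\hat H+[t]-(1-u)\hat A$, the projection formula gives
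\[ \hat E\hat L_u\hat A=\hat E\hat H\hat A+\big(t\deg M-(1-u)\hat M^2\big)(E\cdot\xi_1)\geq 0\,. \]
This proves (\ref{mono}).

For rational $0<\epsilon\leq u$ we obtain from (V2) that
\[ \vol(\hat L_{u-\epsilon})\geq\vol(\hat P-\epsilon\hat A)\geq\hat P^3-3\epsilon\,\hat L_u^2\hat A\,. \]
By (V3) we may replace $\hat P^3$ by $\vol(\hat L_u)$ on the right. Go from $u=1$ to $u=0$ in steps of length $\epsilon$, and let $\epsilon\to 0$. This yields
\[ \vol(\hat L_0)\geq\hat L_1^3-3\int_0^1\hat L_u^2\hat A\,du=\hat L_0^3\,. \]

If $\hat L_0^3\leq 0$ we are done, because $\hat L_0$ is effective. Otherwise let $s\geq 0$ satisfy $3s(L^2)<\hat L_0^3$, and choose a nef $\hat P\leq\hat L_0$ with $\hat P^3>3s(L^2)$. As $P$ and $L$ are nef and $L-P$ is effective, we have $(P^2)\leq(L^2)$. By (V2) the bundle $\hat P-[s]$ is big, so $\hat L_0-[s]$ is effective. Intersecting with $\hx_1\hx_2$ gives $s\leq\hat L_0\hx_1\hx_2$, and the proposition follows.
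\end{proof}

Let $F=(F_v)$ be a collection of functions on $X\times X$ such that $\oo(F)$ is integrable. For positive rational numbers $a,b,\kappa$ we put
\begin{equation} \label{Lhat} \hat L=a\hx_1+b\hx_2-\hD-\kappa\,\oo(F)\,, \end{equation}
and we define the \emph{gain} at $v$ to be
\begin{equation} \label{gain}
\begin{split}
I_v={}&3\kappa\int F_v\,(\beta-2g\mu_1\mu_2)+3\kappa^2\int F_v\,(a\mu_1+b\mu_2-\Gamma)\,dd^cF_v\\
&-\kappa^3\int F_v\,(dd^cF_v)^2\,.
\end{split}
\end{equation}

\begin{cor} \label{gaincor} If the bundle (\ref{Lhat}) satisfies the hypotheses of Proposition \ref{siu}, then
\[ \GS\geq\sum_v I_v\log Nv-3(a+b-2)(ab-a-b)\,e\,. \]
\end{cor}

\begin{proof} We have $(L^2)=2ab-2a-2b-2g+2$. For $F=0$, formulas (\ref{table}) give $\hat L\hx_1\hx_2=(a+b-1)e$ and
\[ \hat L^3=3(a+b)(ab-a-b-2g+2)\,e-\oma+\varphi(X)\,. \]
Using (\ref{zhang}) we find, for $F=0$,
\[ \hat L^3-3(L^2)\hat L\hx_1\hx_2=-\GS-3(a+b-2)(ab-a-b)\,e\,. \]
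Now $(a\mu_1+b\mu_2-\Gamma)^2-(L^2)\mu_1\mu_2=2g\mu_1\mu_2-\beta$. Hence subtracting $\kappa\,\oo(F)$ increases the left hand side by exactly $\sum_vI_v\log Nv$. The result is non-positive by Proposition \ref{siu}.
\end{proof}

\section{Finite places} \label{finite}

Let $v$ be a finite place, and let $\xx$ be the minimal regular model of $X$ at $v$. Let $\delta$ be the total length of the reduction graph, $K$ its canonical divisor, $G$ its admissible Green's function, and $r$ the retraction onto it. We put
\[ F(x,y)=G(r(x),r(y))\,,\qquad R(x)=G(x,x)\geq 0\,. \]
Note that $F=0$ if the reduction is good. Let $\bar\omega$ be $\omega_X$ with the metric given by the relative dualizing sheaf of $\xx$. It is semipositive, with curvature $K$.

\begin{prop} \label{finiteprop} Let $3\leq a,b\leq g$ and $\kappa\leq 1/48$. With $F_v=F$, the bundle $\hat L+p_1^*(N\hx+\kappa\bar\omega)$ is semipositive at $v$ for large $N$, and $I_v\geq\kappa\,\varphi(X_v)$.
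\end{prop}

\begin{proof} We use the description of $\hD$ in \cite{zh}, Section 3. Blowing up the singular points of $\xx\times\xx$ gives a regular model $\yy$. The bundle $\oo(F)$ is integrable, and $\hD=\bar\Delta+\oo(F)$, where $\bar\Delta$ is the closure of $\Delta$ in $\yy$. The restriction of $\oo(\bar\Delta)$ to $\bar\Delta$ is the pullback of $-\bar\omega$. The metric defined by $\bar\Delta$ does not change when we extend the ground field and pass to the new minimal regular model. The last two facts can be read off from local equations $xx'=yy'=\pi$, in which the Green's function of $\bar\Delta$ is
\[ \min\{v(x-y),v(x'-y')\}-\min\{v(x),v(x'),v(y),v(y')\}\,. \]

The class $\bar\Delta+p_1^*\bar\omega$ is semipositive. Indeed, it has degree zero on vertical curves inside $\bar\Delta$, and non-negative degree on all other vertical curves. Since
\[ \hat L+\kappa\,p_1^*\bar\omega=a\hx_1+b\hx_2-(1+\kappa)\hD+\kappa(\bar\Delta+p_1^*\bar\omega) \]
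and $b\geq\frac32(1+\kappa)$, the first assertion follows from (\ref{theta}).

Let $\Theta=\Gamma-dd^cF$ be the curvature of $\bar\Delta$. We claim that for $\hat N$ equal to any of $\hD$, $\bar\Delta$, $\hx_1$, $\hx_2$ we have
\begin{equation} \label{diag} \int F\,\Theta\,c_1(\hat N)=\int R\;c_1(\hat N|_\Delta)\,. \end{equation}
Each such $\hat N$ is a line bundle on $\yy$, twisted by a continuous function on the square of the graph. This function is a uniform limit of functions defined by vertical $\qq$-divisors on the models $\yy$ attached to ramified extensions. Both sides of (\ref{diag}) are continuous under such limits, because $\oo(F)$ and $\oo(R)$ are integrable and intersection numbers are symmetric. So we may assume that $\hat N$ is defined on one of these models. Both measures are then supported over the vertices of its dual complex, and we may replace $F$ by the model function with the same values at the vertices. Now (\ref{diag}) is the projection formula for $\bar\Delta\subset\yy$.

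Put $\rho=\int R\,\mu$ and $\rho_K=\int R\,K$. By (\ref{diag}),
\[ \int F\,\Theta\mu_i=\rho\,,\qquad\int F\,\Theta\Gamma=-(2g-2)\rho\,,\qquad\int F\,\Theta^2=-\rho_K\,. \]
Further $\int F\,\Gamma\mu_i=\int F\mu_1\mu_2=0$, and $\int F\,\Gamma^2=-\varphi(X_v)$ by \cite{zh}, Section 3.5. Writing $\varphi=\varphi(X_v)$, we obtain
\[ I_v=3\kappa\varphi+3\kappa^2\big(\varphi-(a+b+2g-2)\rho\big)-\kappa^3\big((4g-4)\rho-\varphi-\rho_K\big)\,. \]
Hence $I_v\geq 3\kappa\varphi-16\kappa^2g\rho$.

It remains to bound $g\rho$. We have $dd^cR=K-(2g-2)\mu$ and $\int R\,dd^cR\leq 0$, so $\rho_K\leq(2g-2)\rho$. By \cite{zh}, Theorem 1.3.1,
\[ \varphi=\tfrac14\big((10g+2)\rho-\rho_K-\delta\big)\geq(2g+1)\rho-\tfrac14\delta\,. \]
Cinkir's theorem (\cite{ci}, Theorem 2.11) implies that $\delta\leq 39\varphi$ in every genus. Therefore $g\rho\leq 6\varphi$, and $I_v\geq(3\kappa-96\kappa^2)\varphi\geq\kappa\varphi$.
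\end{proof}

\section{Archimedean places} \label{infinite}

In this section $X$ is a compact Riemann surface of genus $g\geq 2$, and $\varphi=\varphi(X)$. The letters $c$ and $C$ denote positive absolute constants that may change from line to line. Any other dependence is shown by a subscript. We write $\dd(f)=\frac1{2\pi}\int|\nabla f|^2$ for the Dirichlet energy, so that $\dd(f)=-\int\bar f\,dd^cf$ for smooth $f$.

Let $\eta_1,\ldots,\eta_g$ be holomorphic differentials, orthonormal for $\frac i2\int\eta\wedge\overline{\eta'}$. Put $\nu_{jl}=\frac i2\eta_j\wedge\overline\eta_l$. Then $g\mu=\sum_j\nu_{jj}$ and $dd^c_yh(x,y)=\mu-\delta_x$. Moreover
\begin{gather}
\Gamma=\mu_1+\mu_2-\frac i2\sum_j\big(\eta_j(x)\wedge\overline\eta_j(y)+\eta_j(y)\wedge\overline\eta_j(x)\big)\,, \label{Gamma}\\
\beta=2\sum_{j,l}\nu_{jl}(x)\,\nu_{lj}(y)\,. \notag
\end{gather}
It follows that $\pm\Gamma\leq(g+1)(\mu_1+\mu_2)$ and $0\leq\beta\leq 2g^2\mu_1\mu_2$. Both marginals of $\beta$ are $2g\mu$.

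Put $\psi_{jl}(x)=\int h(x,y)\nu_{jl}(y)$, and let $\Phi$ be the measure $\frac1{2\pi}\sum_{j,l}|\nabla\psi_{jl}|^2$ on $X$. By (\ref{phi}) its total mass is $\varphi/2$. For a holomorphic differential $\eta$ of norm one, put $\nu_\eta=\frac i2\eta\wedge\overline\eta$ and $\psi_\eta(x)=\int h(x,y)\nu_\eta(y)$. Then
\begin{equation} \label{Phi} \tfrac1{2\pi}|\nabla\psi_\eta|^2\leq\Phi\,,\qquad\int_X\Phi=\varphi/2\,. \end{equation}

\subsection*{A metric of bounded geometry} We modify the hyperbolic metric in the collars around the simple closed geodesics of length $\ell\leq 1/10$. By the collar theorem (\cite{bu}, Chapter 4) these collars are disjoint, and there are at most $3g-3$ of them. In a coordinate $w=s+i\theta$ with $\theta\in\rr/2\pi\zz$, the metric on such a collar is $\lambda(s)|dw|$, where
\[ \lambda(s)=\frac{\ell/2\pi}{\cos(\ell s/2\pi)}\,. \]
At the boundary of the collar $\lambda\geq 1/\pi$. Fix a smooth convex function $\chi_0$ that is constant for $t\leq\log\frac1{20}$ and equals $t$ for $t\geq\log\frac1{10}$. We replace $\log\lambda$ by $\chi_0(\log\lambda)$.

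From now on distances $d(x,y)$ and the area form $dA$ refer to this new metric. Let $A$ be its total area, and let $K$ be the curvature form of the induced metric on $\omega_X$. The function $\log\lambda$ is convex, with $|(\log\lambda)'|=(\lambda^2-\ell^2/4\pi^2)^{1/2}$. This gives the following properties.
\begin{itemize}
\item[(M1)] Every point is the center of a holomorphic chart $z$ onto the unit disk in which the logarithm of the conformal factor is bounded by $C$, together with its first two derivatives. Further $0\leq K\leq C\,dA$.
\item[(M2)] The regions $\lambda<1/20$ are disjoint flat cylinders $Z=(0,L_Z)\times\rr/2\pi\zz$ around essential curves, and $g\leq A\leq C(g+\sum_ZL_Z)$.
\item[(M3)] Adjacent to each end of each $Z$ there is an annulus of diameter at most $C$ on which $K$ has mass at least $c$. These annuli are disjoint.
\end{itemize}

The density of $g\mu$ at a point is the maximum of the densities of the $\nu_\eta$ there. The mean value inequality thus gives the first of the two bounds
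\begin{equation} \label{bergman} g\mu\leq C\,dA\,,\qquad g\mu(Z)\leq C\,. \end{equation}
For the second, expand $\eta$ in a Fourier series on $Z$. At a point with $d_s=\min\{s,L_Z-s\}\geq 1$ one finds $|\eta/dw|^2\leq C(1/L_Z+e^{-2d_s})$.

\begin{lem} \label{gradient} Let $z$ be a chart as in (M1), and let $\chi$ be a fixed cutoff function, equal to $1$ for $|z|\leq 3/4$ and supported in $|z|\leq 7/8$. For $|z(x)|\leq 1/2$, the function $u_x=\partial h(x,\cdot)/\partial z(x)$ is harmonic on $X\setminus\{x\}$, and on all of $X$ we have
\[ \Big|\,u_x-\frac{\chi}{2(z-z(x))}\,\Big|\leq C\,. \]
\end{lem}

\begin{proof} Differentiating $dd^c_yh=\mu-\delta_x$ in $x$ shows that $u_x$ is harmonic away from $x$. The difference $u$ in the statement is smooth. The form $dd^cu$ is bounded, has integral zero, and is supported in $3/4\leq|z|\leq 7/8$. The Poincar\'e inequality on the disk gives $\dd(u)\leq C\dd(u)^{1/2}$, so $\dd(u)\leq C$. By interior estimates the oscillation of $u$ on $|z|\leq 15/16$ is bounded, and by the maximum principle so is its oscillation on $X$. Finally $\int u_x\,\mu=0$, so that $|\int u\,\mu|\leq C$ by (\ref{bergman}).
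\end{proof}

Define a smooth function on $X$ by $R(x)=\lim_{y\to x}\big(h(x,y)+\log d(x,y)\big)$. It is the logarithm of the ratio of the Arakelov metric and our metric on $\omega_X$. Hence
\begin{equation} \label{ddcR} dd^cR=K-(2g-2)\mu\,,\qquad|dd^cR|\leq C\,dA\,. \end{equation}
By Lemma \ref{gradient} and the symmetry of $h$ we have
\begin{equation} \label{grad} |\nabla R|\leq C\,,\qquad|\nabla h(x,y)|\leq C/\min\{d(x,y),1\}\,, \end{equation}
and $h(x,y)=R(x)-\log d(x,y)+O(1)$ for $d(x,y)\leq c$. As $h(x,\cdot)$ is subharmonic away from $x$, the maximum principle gives
\begin{equation} \label{upper} h(x,y)-R(x)\leq\log^+(1/d(x,y))+C\qquad\textrm{for all }x\neq y\,. \end{equation}

\subsection*{The truncated Green's function} Fix a smooth concave function $U_0$ with $U_0(t)=t$ for $t\leq 0$ that is constant for $t\geq 1$. Put $U(t)=T+U_0(t-T)$, where $T$ is at least a large absolute constant $T_0$. We define
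\[ F=R(x)+U\big(h(x,y)-R(x)\big)\,,\qquad q=h-F\,,\qquad\Theta=\Gamma-dd^cF\,. \]
The function $F$ is smooth, and it equals $R(x)+U(\infty)$ for $d(x,y)\leq ce^{-T}$. By (\ref{upper}),
\begin{equation} \label{q} 0\leq q\leq\log^+\big(Ce^{-T}/d(x,y)\big)\,. \end{equation}
With $h_0=h-R(x)$ and $dd^c=d\circ d^c$ we have
\[ \Theta=\delta_\Delta+dd^cq=\big(1-U'(h_0)\big)\big(\Gamma-p_1^*dd^cR\big)-U''(h_0)\,dh_0\wedge d^ch_0\,. \]
From (\ref{bergman}), (\ref{ddcR}) and (\ref{grad}) we read off the following properties.
\begin{itemize}
\item[(T1)] The closed form $\Theta$ is supported in $d(x,y)\leq Ce^{-T}$ and is bounded by $C_T$. On its support, $F=R(x)+O_T(1)$. Further $\Theta|_\Delta=-K$.
\item[(T2)] The restriction $\Theta_x=\mu-dd^c_yF$ of $\Theta$ to $\{x\}\times X$ is a probability measure.
\end{itemize}

Take $T=T_0$ for the moment. By (T1), (T2) and (\ref{q}),
\[ \dd(F(x,\cdot))=\int F(x,\cdot)\,(\Theta_x-\mu)=R(x)+O(1)\,. \]
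So we can fix an absolute constant $C_1$ such that $R_+=R+C_1$ satisfies
\begin{equation} \label{energy} R_+(x)\geq 1+\dd(F(x,\cdot))\,. \end{equation}
By the Cauchy-Schwarz inequality, every smooth real function $f$ satisfies
\begin{equation} \label{capacity} \Big(\int f\,\Theta_x-\int f\mu\Big)^2\leq R_+(x)\,\dd(f)\,. \end{equation}
We put $E=g\int R_+\,\mu$. From (\ref{ddcR}) and $\int R_+\,dd^cR_+\leq 0$ we get
\begin{equation} \label{RK} \int R_+\,K\leq 2E\,. \end{equation}

The quantities $A$ and $E$ play the roles of $\delta$ and $g\rho$ in Section \ref{finite}. The next result is the archimedean analogue of Cinkir's inequality that we need.

\begin{thm} \label{cinkir} There are absolute constants $g_0$ and $C$ such that for $g\geq g_0$ we have $g+A+E\leq C\varphi$.
\end{thm}

The bound for $g$ alone is known in a much sharper form: Wilms \cite{wi2} proves that $\varphi>g-2\log g$ for $g\geq 3$. We include a short argument for the weaker bound in Step 4.

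\begin{proof} Throughout we take $T=T_0$.

\emph{Step 1: we have $E\leq\varphi+CA$.} Fix $x$, and let $u_x$ be as in Lemma \ref{gradient} for a chart centered at $x$. By (\ref{Gamma}), the form $\overline\partial u_x$ is a constant multiple of $\sum_j(\eta_j/dz)(x)\,\overline\eta_j$. As $u_x$ is harmonic, it follows that
\[ \beta\leq C\,dA(x)\,dd^c|u_x|^2\qquad\textrm{off the diagonal.} \]
The function $V_x=R(x)+U(\infty)-F(x,\cdot)$ is smooth and non-negative, and it vanishes in a disk of radius $c$ around $x$. Further $dd^cV_x=\Theta_x-\mu\leq\Theta_x$, and $|u_x|\leq C$ outside this disk. Therefore
\[ \int V_x\,dd^c|u_x|^2=\int|u_x|^2\,dd^cV_x\leq C\,. \]
Integrating over $x$ gives $\int(R(x)+U(\infty)-F)\,\beta\leq CA$. Since $F\leq h$, we conclude that $2g\int R\,\mu\leq\varphi+CA$. This proves Step 1, because $g\leq A$.

\emph{Step 2: harmonic functions attached to a cylinder.} Fix $0<\vartheta\leq 1/1000$. We assume that $g$ is so large that $\mu(Z)\leq\vartheta$ for all $Z$, see (\ref{bergman}). Let $Z$ be a cylinder whose length $L=L_Z$ exceeds a large constant $L_\vartheta$. Let $\gamma_s$ be the circle at height $s$, and let $Z_{s,s'}$ be the part of $Z$ between $\gamma_s$ and $\gamma_{s'}$. We will use the following consequence of Fourier expansion. If $f$ is harmonic on $Z$ with energy at most $\tau$ and $d_s\geq 1$, then on $\gamma_s$ the difference between $f$ and its mean over circles is $O(\sqrt\tau\,e^{-d_s})$, and so is the gradient of this difference.

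For $y\notin\gamma_s$, let $u_s(y)$ be the derivative with respect to $s$ of the mean of $h(\cdot,y)$ over $\gamma_s$. This function is harmonic on $X\setminus\gamma_s$, and $\int u_s\,\mu=0$. For $s<s'$, Stokes' formula gives
\begin{equation} \label{shift} u_{s'}-u_s=\mu(Z_{s,s'})-\mathbf 1_{Z_{s,s'}}\,. \end{equation}
Thus $u_s$ jumps by $1$ across $\gamma_s$, and $du_s$ extends to a harmonic form $\alpha$ on $X$ that does not depend on $s$. By (\ref{grad}) and (\ref{shift}) we have $|u_s|\leq C$.

Let $\tau$ be the energy of $u_s$ on $X\setminus\gamma_s$. By Stokes' formula, the mean of $u_s$ over circles has slope $-\tau$ on both sides of $\gamma_s$. Let $m(s)$ be the average of the means of the two boundary values of $u_s$ on $\gamma_s$. From (\ref{shift}) we get
\begin{equation} \label{m} m(s')=m(s)-\tau(s'-s)+\mu(Z_{s,s'})\,. \end{equation}

For $\eta$ of norm one, the mean of $\psi_\eta$ over $\gamma_s$ has derivative $J_\eta(s)=\int u_s\,\nu_\eta$. We say that $Z$ is of \emph{type I} if $\int_0^LJ_\eta^2\,ds\geq\vartheta^2L/8$ for some $\eta$. By (\ref{Phi}),
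\begin{equation} \label{typeI} \sum_{\textrm{type I}}L_Z\leq 4\varphi/\vartheta^2\,. \end{equation}
We claim that if $Z$ is not of type I, then
\begin{equation} \label{balanced} \tau>0\,,\qquad|m(s)|\leq 10\vartheta\textrm{ for all }s\,,\qquad\tau L\leq 21\vartheta\,. \end{equation}

Suppose first that $\tau=0$. Then $\gamma_s$ separates $X$ into two parts $X_s^-$ and $X_s^+$, both of positive genus, and $u_s=\mathbf 1_{X_s^+}-\mu(X_s^+)$. By symmetry we may assume that $\mu(X^-_{L/2})\geq 1/2$. Choose a non-zero real harmonic form that is exact, say equal to $df$, on $X_s^-\cup Z$. Let $\eta$ be the holomorphic differential of norm one whose real part is proportional to it. The flux of $f$ through $\gamma_s$ vanishes. So by Stokes' formula, the energy of $f$ on $X_s^-$ is the mean over $\gamma_s$ of the product of the non-constant Fourier parts of $f$ and $\partial_sf$. This gives $\nu_\eta(X_s^-)\leq Ce^{-2d_s}$. Hence
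\[ J_\eta(s)=\mu(X_s^-)-\nu_\eta(X_s^-)\geq\tfrac12-Ce^{-2d_s}\qquad\textrm{for }s\geq L/2\,, \]
and $Z$ is of type I.

Now suppose that $\tau>0$, and let $\eta$ be the normalization of $\alpha+i*\alpha$. Then $\nu_\eta=|\nabla u_s|^2/2\pi\tau$. Let $u_\pm$ be the boundary values of $u_s$ on $\gamma_s$, so that $u_+-u_-=1$. Stokes' formula shows that $\tau J_\eta(s)$ is the mean over $\gamma_s$ of $-\frac12(u_++u_-)$ times the normal component of $\alpha$. Hence
\[ J_\eta(s)=m(s)+O(e^{-2d_s})\qquad\textrm{for }d_s\geq 1\,. \]
By (\ref{m}), the function $m$ differs by at most $\vartheta$ from an affine function. If $|m|>10\vartheta$ somewhere, then $|m|\geq 3\vartheta$ on an interval of length $L/4$. In that case $|J_\eta|\geq\vartheta$ on an interval of length $L/8$, and $Z$ is of type I. So $|m|\leq 10\vartheta$ if $Z$ is not of type I, and then (\ref{m}) gives $\tau L\leq 21\vartheta$. This proves the claim.

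\emph{Step 3: we have $A+E\leq C(g+\varphi)$.} Consider the cylinders longer than $L_\vartheta$ that are not of type I. We say that such a cylinder is of \emph{type II} if $\int u_{L/2}^2\,\mu\geq 1/100$, and of \emph{type III} otherwise.

For a cylinder of type II, (\ref{shift}) and $\mu(Z)\leq 1/1000$ imply that $\int u_s^2\,\mu\geq 1/400$ for all $s$. Fix $y\in X$. If $\gamma_s$ avoids the support of $q(y,\cdot)$, then $u_s(y)$ is the derivative of the mean of $F(y,\cdot)$ over $\gamma_s$. The remaining values of $s$, over all cylinders together, form a set of measure at most $C$. By (\ref{energy}) and $|u_s|\leq C$ we obtain
\[ \sum_{\textrm{type II}}\int_0^{L_Z}u_s(y)^2\,ds\leq C\,R_+(y)\,. \]
Integrating against $\mu$ gives
\begin{equation} \label{typeII} \sum_{\textrm{type II}}L_Z\leq CE/g\,. \end{equation}

For a cylinder of type III, consider $f=\cos(2\pi u_{L/2})$. This function is smooth on $X$, with $\dd(f)\leq 4\pi^2\tau$ and $\int f\mu\geq 1-2\pi^2/100\geq 4/5$. On $Z_{1,3}$ we have
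\[ u_{L/2}=-\tfrac12+m(L/2)+\tau(L/2-s)+O(\sqrt\tau)\,. \]
By (\ref{balanced}) this is within $1/10$ of $-1/2$, provided that $L_\vartheta$ is large. So $f\leq-1/5$ on $Z_{1,3}$. For $x\in\gamma_2$ the measure $\Theta_x$ is supported in $Z_{1,3}$, and (\ref{capacity}) yields $1\leq 4\pi^2\tau R_+(x)$. With (\ref{balanced}) we get $L_Z\leq C\vartheta R_+(x)$. As $R_+\geq 1$ and $|\nabla R_+|\leq C$, a bound of the same form holds for every $x$ in the adjacent annulus of (M3). Summing over the cylinders and using (\ref{RK}), we find
\begin{equation} \label{typeIII} \sum_{\textrm{type III}}L_Z\leq C\vartheta\int R_+\,K\leq C\vartheta E\,. \end{equation}

The remaining cylinders have total length at most $3gL_\vartheta$. From (M2), (\ref{typeI}), (\ref{typeII}) and (\ref{typeIII}) we conclude that
\[ A\leq C_\vartheta(g+\varphi)+C(\vartheta+1/g)E\,, \]
where $C$ does not depend on $\vartheta$. Insert the bound of Step 1, and choose first $\vartheta$ small and then $g_0$ large. This proves Step 3.

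\emph{Step 4: we have $g\leq C\varphi$.} Let $p$ be the density of $g\mu$ with respect to $dA$. Given $x$, choose $\eta$ of norm one such that $\nu_\eta$ has density $p(x)$ at $x$. Let $D_x$ be the chart centered at $x$, with its cutoff function $\chi$. The mean value inequality gives $\int\chi\,\nu_\eta\geq c\,p(x)$. On the other hand $\int\chi\,\mu\leq C/g$, and by (\ref{Phi}),
\[ \int\chi\,(\nu_\eta-\mu)=\int d\chi\wedge d^c\psi_\eta\leq C\,\Phi(D_x)^{1/2}\,. \]
Thus $p(x)^2\leq C\Phi(D_x)+C/g^2$. Integrating over $x$, we obtain
\[ g^2=\Big(\int p\,dA\Big)^2\leq A\int p^2\,dA\leq CA\,(\varphi+A/g^2)\,. \]
If $\varphi\leq g$, then $A\leq Cg$ by Step 3, and so $g\leq C(\varphi+1/g)$. For large $g$ this gives $g\leq C\varphi$. The theorem now follows from Step 3.
\end{proof}

\begin{prop} \label{infiniteprop} There are absolute constants $T$ and $\kappa_0\in(0,1)$ with the following property. Let $g\geq g_0$, $3\leq a,b\leq g$ and $\kappa\leq\kappa_0$, and take $F_v=F$. Then $\hat L+N\hx_1$ has positive curvature at $v$ for large $N$, and $I_v\geq\kappa\varphi$.
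\end{prop}

\begin{proof} The curvature form of $\hat L$ is smooth. By (T2), its restriction to $\{x\}\times X$ is $(b-1-\kappa)\mu+\kappa\Theta_x$, which is positive. As $\mu$ is positive, the first assertion follows by compactness.

We have $\beta\leq Cg\,\mu(x)\,dA(y)$, so (\ref{q}) gives $\int q\,\beta\leq Cge^{-2T}$. By Theorem \ref{cinkir} we can fix $T$ so that this is at most $\varphi/2$. From now on $T$ is an absolute constant. We find
\[ \int F\,(\beta-2g\mu_1\mu_2)=\varphi-\int q\,\beta+2g\int q\,\mu_1\mu_2\geq\varphi/2\,. \]

In the other two terms of (\ref{gain}) we substitute $dd^cF=\Gamma-\Theta$. The integrals without $\Theta$ satisfy
\[ \int F\,\Gamma\mu_i=-\int q\,\mu_1\mu_2=O(1)\,,\qquad\int F\,\Gamma^2=O(\varphi+1)\,. \]
On the support of $\Theta$ we have $|F|\leq C\min\{R_+(x),R_+(y)\}$, by (T1) and (\ref{grad}). Since $\Theta$ is bounded and $\pm\Gamma\leq(g+1)(\mu_1+\mu_2)$, it follows that
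\[ \int F\,\Theta\mu_i=O(E/g)\,,\qquad\int F\,\Theta\Gamma=O(E)\,. \]
Finally $\int F\,\Theta^2=\int R(x)\,\Theta^2+O(A)$ by (T1). Write one factor $\Theta$ as $\delta_\Delta+dd^cq$ and integrate by parts. Using (\ref{ddcR}), (\ref{q}) and (\ref{RK}) we get
\[ \int R(x)\,\Theta^2=-\int R\,K+\int q\,\Theta\wedge p_1^*dd^cR=O(E+A)\,. \]
As $a,b\leq g$, Theorem \ref{cinkir} now shows that $I_v\geq\frac32\kappa\varphi-C\kappa^2\varphi$ for $\kappa\leq 1$. The proposition follows.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{key}] Fix a positive rational number $\kappa\leq\min\{\kappa_0,1/48\}$. Take $F_v$ as in Section \ref{finite} at the finite places, and as in Proposition \ref{infiniteprop} at the archimedean places. Give $\bar\omega$ the Arakelov metric at the archimedean places. By Propositions \ref{finiteprop} and \ref{infiniteprop}, the bundle (\ref{Lhat}) satisfies the hypotheses of Proposition \ref{siu} with $\hat M=N\hx+\kappa\bar\omega$ for large $N$. Moreover $I_v\geq\kappa\,\varphi(X_v)$ for all $v$. Now apply Corollary \ref{gaincor}.
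\end{proof}

It remains to find a suitable ample class. For this we work over an algebraically closed field of characteristic zero. For an irreducible curve $D\subset X\times X$ put $d_i=(D\cdot\xi_i)$ and $t(D)=(D\cdot\Delta)-d_1-d_2$. By the definition of $\sigma(X)$,
\begin{equation} \label{seshadri} \sigma(X)\,(D\cdot\Delta)\leq(2g-2)(d_1+d_2)\,. \end{equation}
Suppose that $D$ is not a fiber. By the Hurwitz formula its arithmetic genus is at least $1+(g-1)\max\{d_1,d_2\}$. The adjunction formula then gives
\begin{equation} \label{adjunction} (D^2)\geq-(2g-2)\min\{d_1,d_2\}\,. \end{equation}
The Hodge index theorem, applied to $\Delta-\xi_1-\xi_2$ and $D-d_2\xi_1-d_1\xi_2$, gives $t(D)^2\leq 2g(2d_1d_2-(D^2))$. Hence
\begin{equation} \label{hodge} t(D)\leq 2\sqrt{gd_1d_2}+2g\sqrt{\min\{d_1,d_2\}}\,. \end{equation}

\begin{prop} \label{ample} Let $n$ be a positive integer, and suppose that $\sigma(X)\geq 64n^2$. Then $L=(1+g/n)\xi_1+(1+4n)\xi_2-\Delta$ is ample.
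\end{prop}

\begin{proof} We apply Nakai's criterion. We have $(L^2)=6g$, and $L$ has positive degree on $\Delta$ and on the fibers. For any other irreducible curve $D$,
\[ (L\cdot D)=\frac gn\,d_1+4n\,d_2-t(D)\,. \]
If $d_1>16n^2$, then $\frac g{2n}d_1+2nd_2\geq 2\sqrt{gd_1d_2}$ and $\frac g{2n}d_1>2g\sqrt{d_1}$. So $(L\cdot D)>0$ by (\ref{hodge}).

Suppose that $d_1\leq 16n^2$. Let $W\to X$, of degree $w$, be the Galois closure of the first projection of the normalization of $D$. The pullback of $D$ to $W\times X$ is the sum of the graphs of $d_1$ distinct maps $y_i\colon W\to X$, each of degree $wd_2/d_1$. Each graph has self-intersection $-(2g-2)wd_2/d_1$. Apply (\ref{seshadri}) to the image of $(y_i,y_j)$. It shows that two distinct graphs have intersection number at most $(2g-2)\cdot 2wd_2/(d_1\sigma(X))$. Therefore
\[ (D^2)\leq-(2g-2)\,d_2\Big(1-\frac{2(d_1-1)}{\sigma(X)}\Big)\leq-(g-1)\,d_2\,. \]
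Together with (\ref{adjunction}) this gives $d_2\leq 2d_1$. By (\ref{seshadri}) we obtain $(D\cdot\Delta)\leq 6gd_1/\sigma(X)<gd_1/n$. So again $(L\cdot D)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}] Let $g_0$ and $\kappa$ be as in Theorem \ref{key}. Choose an integer $n\geq\max\{8/\kappa,g_0\}$ and put $\sigma_0=64n^2$. If $\sigma(X)\geq\sigma_0$, then $g\geq\sigma_0^2/4=1024n^4$. The numbers $a=1+g/n$ and $b=1+4n$ lie in $[3,g]$, and
\[ 3(a+b-2)(ab-a-b)=3(g/n+4n)(4g-1)\leq\frac4n\,(2g-2)^2\,. \]
Proposition \ref{ample} and Theorem \ref{key} give
\[ \GS\geq\kappa\,\varphi(X)-\frac\kappa2\,\oma\,. \]
By (\ref{zhang}) we also have $\GS\geq\oma-\varphi(X)$. Adding $\kappa$ times this inequality to the previous one, we find
\[ (1+\kappa)\GS\geq\frac\kappa2\,\oma\,. \]
This proves the first inequality. In particular $\GS\geq 0$, so $\oma\geq\frac25\varphi(X)$ by (\ref{zhang}). The finite places contribute non-negatively to $\varphi(X)$. By Theorem \ref{cinkir}, the archimedean places contribute at least an absolute positive constant times $g[k:\qq]$. This proves the second inequality.
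\end{proof}

\section{Curves with large Seshadri constant}

In this section we prove Theorem \ref{examples} and the two corollaries.

\begin{proof}[Proof of Theorem \ref{examples}] Put $\sigma=\sigma_0+1$.

(a) Suppose that the function field of $X$ is generated by functions of degree at most $d$, and let $D\neq\Delta$ be an irreducible curve in $X\times X$. For one of the generators $f$, the divisor $f(x)=f(y)$ does not contain $D$. This divisor contains $\Delta$ and is numerically equivalent to $\deg f\cdot(\xi_1+\xi_2)$. So $(D\cdot\Delta)\leq d(d_1+d_2)$, and therefore $\sigma(X)\geq(2g-2)/d$. For a complete intersection of hypersurfaces of degrees $e_i\geq 2$ we can take $d=\prod e_i$. We obtain $\sigma(X)\geq\sum_i(e_i-1)-2$. The right hand side is smaller than $\sigma$ for only finitely many types $(e_i)$, hence only in bounded genus.

(d) Suppose that $g\geq 64\sigma^2$ and $\sigma(X)<\sigma$. Then there is an irreducible curve $D$ with $(D\cdot\Delta)>(2g-2)s/\sigma$, where $s=d_1+d_2$. It is neither $\Delta$ nor a fiber. By (\ref{hodge}),
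\[ \frac{gs}{\sigma}<(D\cdot\Delta)\leq 2\sqrt g\,s+2g\sqrt s\leq\frac{gs}{4\sigma}+2g\sqrt s\,. \]
Hence $s<8\sigma^2$, and $D$ has more than $g/\sigma$ fixed points. So we can take $n_0\geq 64\sigma^2$ in (d).

(b) If the gonality is at least $64\sigma^2$, then so is $g$. Suppose that $\sigma(X)<\sigma$, and let $D$ be as in the proof of (d). It acts on the jacobian as multiplication by an integer $-m$. The Lefschetz formula gives $2gm=t(D)>0$, and (\ref{hodge}) gives $m\leq 2s$. The effective divisors $D(x)+mx$ for $x\in X$ are linearly equivalent and not all equal. Their degree is less than $24\sigma^2$, which contradicts the assumption on the gonality.

(c) Hwang and To \cite{ht} prove that the hyperbolic area of a curve $D\neq\Delta$ in $X\times X$ is at least $(D\cdot\Delta)$ times a function of the injectivity radius of $X$, and this function tends to infinity. See also \cite{bt}, Section 5. The area of $D$ is a fixed multiple of $(K_{X\times X}\cdot D)$, so $\sigma(X)$ tends to infinity with the injectivity radius.
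\end{proof}

\begin{proof}[Proof of Corollary \ref{open}] Since $K_{X\times X}$ is ample, we have $\sigma(X)>\sigma_0$ if and only if $K_{X\times X}-\sigma_0\Delta$ is ample. This is an open condition on $\mm_g$, defined over $\qq$. A very general complex curve has gonality $\lfloor(g+3)/2\rfloor$, and its jacobian has endomorphism ring $\zz$. So $U_g$ is non-empty for large $g$, by Theorem \ref{examples}(b). By \cite{yu3}, Theorem 1.4, the number $\oma/[k:\qq]$ is at least a positive constant depending on $g$ times $\max\{h_\mathrm{F}(X),1\}$. Now apply Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ceresa}] Suppose that $\Delta_\xi=0$. Spread out $X$ and a rational equivalence that witnesses this over a finitely generated $\qq$-algebra. Specialize at a closed point where $K_{X\times X}-\sigma_0\Delta$ remains ample. We obtain a curve over a number field with $\sigma(X)>\sigma_0$ and $\Delta_\xi=0$. Then $\GS=0$, contradicting Theorem \ref{main}. By \cite{zh}, Theorem 1.5.5, the Ceresa cycle based at $\xi$ vanishes if and only if $\Delta_\xi$ does. The last assertion follows from Theorem \ref{examples}(a).
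\end{proof}

\begin{remark} The complement of $U_g$ is small. By Theorem \ref{examples}(b), it consists of curves of gonality less than $n_0$ and of curves whose jacobian has non-trivial endomorphisms. Families of the latter have dimension at most $2g-2$ by \cite{cgt}. So the complement of $U_g$ has codimension at least $g-2n_0$ in $\mm_g$.
\end{remark}

\end{document}
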